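\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\les}{\lesssim}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1} #2.\par\nopagebreak\smallskip}

\title[Generic type II blow up at the threshold]{Type II blow up is the generic threshold dynamics for the four dimensional energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
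Let $\Sigma$ be the boundary in $\dot H^1(\R^4)$ of the set of data for which the solution of $\pa_tu=\Delta u+u^3$ decays to zero. Schweyer constructed radial solutions near the ground state which concentrate one bubble in finite time at the speed
$$\la(t)\sim c\,\frac{T-t}{|\log(T-t)|^2}.$$
We prove that this regime occurs on an open and dense subset of $\Sigma$, without symmetry and without restriction on the energy. This subset is a Lipschitz hypersurface which separates decay from finite time blow up. The profile left at the blow up time behaves like $-c/|\log|x-x^*||$ near the singular point, with the same constant $c$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
We study the equation
\begin{equation}\label{eq}
\pa_tu=\Delta u+u^3,\qquad u(0)=u_0\in\dot H^1(\R^4).
\end{equation}
It is the gradient flow of the scale invariant energy $E(u)=\frac12\int|\nabla u|^2-\frac14\int u^4$. Its positive stationary solutions are the bubbles
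$$Q_p(x)=Q_\la(x-z),\qquad Q_\la(x)=\frac1\la Q\Big(\frac x\la\Big),\qquad Q(x)=\frac1{1+|x|^2/8},\qquad p=(\la,z).$$

Filippas, Herrero and Vel\'azquez \cite{FHV} predicted a sequence of type II blow up speeds for \eqref{eq}. Schweyer \cite{S} obtained the first one. He found radial data with energy arbitrarily close to $E(Q)$ such that $u(t)-Q_{\la(t)}\to u^*$ in $\dot H^1$, with $\Delta u^*\in L^2$ and $\la(t)\sim c(T-t)|\log(T-t)|^{-2}$. He also observed that this regime has codimension one in a weak sense. Del Pino, Musso, Wei and Zhou \cite{DMWZ} produced the same speed at several prescribed points. Other speeds of the sequence are treated in \cite{LSW,Z}, and blow up in infinite time in \cite{WZZ}. All these results are constructions from well prepared data.

For general solutions which are bounded in $\dot H^1$, Aryan \cite{A1,A2} proved bubble decompositions, and T.~Kim \cite{K} showed that a radial one carries at most one bubble. These results do not determine the speed. The situation is different in dimensions at least seven. There the flow near $Q$ is classified \cite{CMR}, and type II blow up does not occur \cite{MTZ}.

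\subsection{Statement of the result}
Let $T(u_0)\in(0,\infty]$ be the life time of the solution, and
$$\cB=\{u_0\in\dot H^1:\ T(u_0)=\infty,\ \ u(t)\to0\text{ in }\dot H^1\},\qquad \Sigma=\pa\cB .$$
The set $\cB$ is open. We show that Schweyer's regime is the generic one on the whole threshold $\Sigma$.

\begin{theorem}[Generic dynamics on the threshold]\label{main}
There is a relatively open and dense subset $\Sigma_*$ of $\Sigma$ with the following properties.

{\rm(i)} If $u_0\in\Sigma_*$, the solution blows up at a finite time $T$ and at a single point $x^*$. After possibly changing $u$ into $-u$, there are $u^*\in\dot H^1$ and $c=c(u_0)>0$ such that, as $t\to T$,
\begin{equation}\label{law}
u(t)-Q_{\la(t)}(\cdot-x^*)\to u^*\ \text{ in }\dot H^1,\qquad \la(t)=(c+o(1))\frac{T-t}{|\log(T-t)|^2}.
\end{equation}
Moreover,
\begin{equation}\label{profile}
\Delta u^*\in L^2,\qquad u^*(x)=-\frac{c+o(1)}{|\log|x-x^*||}\ \text{ as }x\to x^*.
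\end{equation}

{\rm(ii)} Near each point of $\Sigma_*$, the set $\Sigma$ is a Lipschitz hypersurface of $\dot H^1$. The solutions decay to zero on one side and blow up in finite time on the other.
\end{theorem}

\noindent{\it Comments on the result}
\smallskip

{\it 1. Relation with \cite{S}.} By \cite{GR}, $aQ\in\cB$ for $0<a<1$, so $Q\in\Sigma$. Hence $\Sigma_*$ contains data arbitrarily close to $Q$, and Lemma \ref{graph} allows us to take them in the Schwartz class. The proof can also be run within the radial class, where it gives back the theorem of \cite{S}. By \eqref{profile}, $u^*$ is not H\"older continuous, so the exponent in $\Delta u^*\in L^2$ cannot be increased.

{\it 2. Exceptional dynamics.} All other behaviours on $\Sigma$ together form a nowhere dense subset. This includes other speeds, several bubbles, sign changing bubbles and global existence. For the last one the topology matters, because we use perturbations at large scales. We do not classify the exceptional set, and we do not determine the type of the blow up beyond the threshold.

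{\it 3. Strategy.} No approximate solution is constructed. A local regularity theory shows that one collapsing bubble either obeys \eqref{law} or is \emph{degenerate}, with $\la\les(T-t)^{1.9}$ (Section \ref{s2}). Baire's theorem reduces the problem to finitely many positive bubbles (Section \ref{s3}). These cannot collide, and they generically collapse in finite time (Section \ref{s4}). We then compare two threshold solutions (Sections \ref{s5} and \ref{s6}). This leaves only one bubble. It also shows that, along a suitable curve of degenerate solutions, the blow up time would have increments at least $c|\theta-\theta'|^{2/3}$ of a fixed sign, which is impossible.

{\it 4. Borrowed ideas.} The $\dot H^2$ coercivity and the correction of the scale by a localized resonance follow \cite{S}; see also \cite{K}. The nonlocal law for $\la$ in Section \ref{s6} is related to those of \cite{DDW,DMWZ}. The iteration in Section \ref{s2} is of Campanato type. One sided perturbations are a classical route to genericity for monotone flows \cite{Hi}, and were used for the mean curvature flow in \cite{CCMS}.

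\medskip\noindent{\bf Notations.}
We write $(\cdot,\cdot)$ for the $L^2$ product, $\|\cdot\|_q$ for the $L^q$ norm, $[h]_r=r^{-1}\|h\|_{L^4(B_r)}$, and $h^e,h^o$ for the even and odd parts of $h$. The radial cut off $\chi_r=\chi(\cdot/r)$ equals $1$ on $B_r$ and $0$ outside $B_{2r}$. We fix $\e=10^{-3}$ and put
$$\s=\la+|x|,\qquad H=-\Delta-3Q_\la^2,\qquad Z_0=\pa_\la Q_\la,\qquad Z_i=-\pa_iQ_\la\quad(1\le i\le4).$$
Then $HZ_q=0$, $\int Q_\la^3=32\pi^2\la$, and $Z_0=8|x|^{-2}+O(\la^2|x|^{-4})$. The bounds
$$|Z_0|\les\s^{-2},\qquad |Z_i|\les\la\s^{-3},\qquad|\nabla Z_0|\les\s^{-3},\qquad|\pa_\la Z_0|+|\nabla Z_i|\les\la\s^{-4}$$
are preserved by $\la\pa_\la$. For $\la=1$ we fix $Y=\chi_KQ$, with $K$ so large that $(HY,Y)<0$. We also fix $\Psi_q\in C_c^\infty(B_1)$, radial for $q=0$ and odd for $q\geq1$, with $(Z_q,\Psi_{q'})=\delta_{qq'}$ and $(Y,\Psi_q)=0$. At the scale $\la$, the same letters denote $\la^{-2}Y(x/\la)$ and $\la^{-2}\Psi_q(x/\la)$.

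We use the following standard facts.
\begin{itemize}
\item[(F1)] Equation \eqref{eq} is locally well posed in $C_t\dot H^1\cap L^4_tL^8_x$, with a $C^1$ flow which is stable under forcing terms small in $L^2_{t,x}$. The function $T$ is lower semicontinuous. Solutions are smooth for $t>0$ and exist as long as they are bounded. The comparison principle holds, and $\frac d{dt}E(u)=-\|\pa_tu\|_2^2$. Data which are small in $L^4$ belong to $\cB$, satisfy $\|u(t)\|_4+\sqrt t\|u(t)\|_\infty\les\|u_0\|_4$, and depend on $u_0$ in a Lipschitz way for these norms. See \cite{W,BC,GR}.
\item[(F2)] If $\|u(s)\|_{L^4(B_r(x))}$ is small for $t-r^2<s<t$, then $|\nabla^ju(t,x)|\les r^{-1-j}$.
\item[(F3)] The kernel of $H$ in $\dot H^1$ is spanned by the $Z_q$ \cite{BE}.
\item[(F4)] Let $f_n$ be bounded in $\dot H^1$, with $E'(f_n)\to0$ in $\dot H^{-1}$ and $\|(f_n)_-\|_4\to0$. Along a subsequence, $f_n=\sum_{j=1}^kQ_{p_{j,n}}+o(1)$ in $\dot H^1$ for some $k\ge0$, and $\la_i\la_j/d_{ij}^2\to0$ for $i\ne j$, where $d_{ij}=\max(|z_i-z_j|,\la_i,\la_j)$. See \cite{St,CGS}.
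\end{itemize}

\section{Local dynamics of one bubble}\label{s2}

\subsection{Modulation equations}
We say that a solution $u$ \emph{carries a bubble of radius $R$} on a time interval $I$ if there is a $C^1$ map $p=(\la,z)$ such that
$$g(t,x)=u(t,x+z(t))-Q_{\la(t)}(x)$$
satisfies $(g,\Psi_q)=0$ for $0\le q\le4$, and
$$\sup_I\Big(\frac\la R+\|g\|_{L^4(B_R)}+\|\nabla g\|_{L^2(B_R)}\Big)+\|\pa_tu\|_{L^2(I\times\R^4)}\le\eta_*.$$
Here $\eta_*$ is a small universal constant. The equation for $g$ is
\begin{equation}\label{eqg}
\pa_tg+Hg=-p'\cdot Z+z'\cdot\nabla g+N(g),\qquad N(g)=3Q_\la g^2+g^3 .
\end{equation}
Differentiating the orthogonality conditions gives
\begin{equation}\label{mod}
p_q'=(N(g)-Hg,\Psi_q)+\la'(g,\pa_\la\Psi_q)-z'\cdot(g,\nabla\Psi_q).
\end{equation}
Since $N(g)-Hg=(\pa_tu)(\cdot+z)$, and by parity,
\begin{equation}\label{mod2}
|p'|\les\|\pa_tu\|_2,\qquad|p'|\les[g]_\la\le\eta_*/\la,\qquad|z'|\les[g^o]_\la .
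\end{equation}
Thus $p$ moves by $O(\eta_*r)$ during a time $r^2$. By (F2), in the fixed frame $u-Q_p$ solves a heat equation with potential $O(\s^{-2})$ and source $O(|p'|\s^{-2})$. If $\s\le R/4$ and $J=(t-\s^2,t)\subset I$, interior estimates give
\begin{equation}\label{pointwise}
|g(t,x)|\les\sup_J\,[g]_{2\s}+\s^{-1}\|p'\|_{L^2(J)}\les\eta_*/\s .
\end{equation}

For a radial weight $\Theta(t,x)$ we define
\begin{equation}\label{defM}
\varphi=\Theta Z_0,\qquad\mu(\la)=\int_0^\la(Z_0,\Theta Z_0)\,d\la,\qquad M=\mu(\la)+(g,\varphi),\qquad P=-(g^o,\nabla\varphi).
\end{equation}
Letting $\pa_t$ act on $\Theta$ only, we obtain from \eqref{eqg}
\begin{equation}\label{dM}
M'=\pa_t\mu+(g,(\pa_t-H)\varphi)+\la'(g,\pa_\la\varphi)+(N(g),\varphi)+z'\cdot P .
\end{equation}
Since $Z_0$ is homogeneous of degree $-2$ in $(\la,x)$,
\begin{equation}\label{gauss}
(\pa_t-H)\varphi=\frac{\la}{t'-t}\,\pa_\la\varphi\qquad\text{for}\quad\Theta=e^{-|x|^2/4(t'-t)}.
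\end{equation}

\subsection{The linear estimate}
For $t\le T$ let $I_r=I_r(t)=(t-r^2,t+r^2)\cap(-\infty,T)$. We allow this window to be cut at $T$ only if $\la\to0$ at $T$, and then we set $\la(T)=0$. Define
\begin{gather*}
\|h\|_{\cH(r)}=\|\nabla^2h\|_{L^2(B_r)}+\|\la^{1/2}\s^{-5/2}h\|_{L^2(B_r)},\qquad\cH=\cH(\infty),\\
S(h;r)=\sup_{I_r}\big([h]_r+r^{-1}\|\nabla h\|_{L^2(B_r)}\big)+r^{-1}\|h\|_{L^2(I_r;\cH(r))},\\
W(h;r)=\sup_{I_r}r^{-4}\|h\|_{L^1(B_r)},\qquad|F|_r=r^{-1}\|F\|_{L^2(I_r\times B_r)}.
\end{gather*}
Note that $[h]_{C\la}\les\|h\|_{\cH(r)}$ for fixed $C$ with $C\la\le r$. The next lemma is proved in the appendix.

\begin{lemma}\label{lin}
Let $\eta$ be small and $\la/r+|\la\la'|\le\eta$ on $I_r$. Let $h\in L^2(I_r;\cH(r))$ satisfy $(h,\Psi_q)=0$ and
\begin{equation}\label{eqh}
\pa_th+Hh=c(t)\cdot Z+F+G\qquad\text{on }I_r\times B_r
\end{equation}
for some $c(t)\in\R^5$. Assume that $G$ is \emph{admissible}, in the sense that for $\zeta=\chi_{r/2}$
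$$\|\zeta^4G\|_2\les\eta\|\zeta^4h\|_\cH+r^{-1}\|\zeta^4\nabla h\|_2+r^{-2}\|\zeta^4h\|_2 .$$

{\rm(i)} We have $S(h;r/2)\les W(h;r)+|F|_r$.

{\rm(ii)} There is a solution $h_0$ of the linear heat equation on $I_{r/2}\times B_{r/2}$ such that
$$W(h-h_0;r/2)\les\omega\,W(h;r)+|F|_r+|G|_{r/2},\qquad\omega=|\log\eta|^{-1/2}.$$
If $c_0=0$, one can take $\omega=\sup\la/r$.

{\rm(iii)} Suppose that the window is also cut on the left at $t_0\le t$, and that $h(t_0)=aY+f_0$ on $B_r$ for some $a\in\R$. Then {\rm(i)} holds with $[f_0]_r+r^{-1}\|\nabla f_0\|_{L^2(B_r)}$ added to the right side.
\end{lemma}

\subsection{Regularity of the radiation}

\begin{proposition}\label{reg}
Let $u$ carry a bubble of radius $1$ on $I_1(t)$, and put $A=W(g;1)$, $\la=\la(t)$. There is a universal $r_0>0$ such that for $\la\le r\le r_0$, and at time $t$ for $\s\le r_0$,
\begin{gather}
S(g;r)\les Ar^{-\e},\qquad|g|\les A\s^{-\e},\qquad|p'|\les A\la^{-\e},\label{rough}\\
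S(g^o;r)\les Ar,\qquad|z'|\les A\la.\label{odd}
\end{gather}
If moreover $t+1\le T$, then
\begin{equation}\label{even}
S(g^e;r)\les\la^{0.49}+Ar^{1.97},\qquad|g|\les\la^{0.49}+A\s,\qquad|\la'|\les\la^{0.49}.
\end{equation}
\end{proposition}

The last estimate is an analogue of the bound $|f'|\les\sqrt f$ for a nonnegative $C^2$ function $f$.

\begin{proof}
We fix a small $\theta$, take $\eta_*$ small in terms of $\theta$, and write $r_n=\theta^nr_0$.

\step1{Rough bound}
The term $G=N(g)+z'\cdot\nabla g$ is admissible for $h=g$. Indeed, $Q_\la|g|\les\eta_*\la\s^{-3}$ by \eqref{pointwise}, and $\|z'\cdot\nabla g\|_{L^2(B_r)}\les\eta_*[g]_\la$. For the cubic term we write $\zeta^4g^3=(\zeta^4g)^3+(1-\zeta^8)g^2\zeta^4g$, and use \eqref{pointwise} and $\|f^3\|_2\les\|f\|_4^2\|\nabla^2f\|_2$. In the same way $|G|_{r/2}\les\eta_*S(g;r/2)$. The same bounds, Lemma \ref{coer} and the identity $Hg=N(g)-\pa_tu$ show that $g\in L^2(I_r;\cH(r))$.

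Lemma \ref{lin} therefore applies when $r/\la$ exceeds a large constant. Interior estimates for $h_0$ give
$$W(g;\theta r)\le\big(C+C_\theta(\omega+\eta_*)\big)W(g;r)\le\theta^{-\e}W(g;r).$$
Iterating, and using \eqref{mod2} and \eqref{pointwise}, we get \eqref{rough}. The argument applies at every time of $I_{1/2}(t)$. Hence $|(\la^{1+\e})'|\les1$ there, and
\begin{equation}\label{lam}
\sup_{I_r}\la\les\la(t)+r^{2-2\e}.
\end{equation}

\step2{The odd part}
The function $g^o$ solves \eqref{eqh} with $c_0=0$, $F=(g^3)^o$ and $G=z'\cdot\nabla g^e+6Q_\la g^eg^o$. By \eqref{mod2} and \eqref{rough}, $G$ is admissible, $|G|_{r/2}\les r^{1-\e}S(g^o;r/2)$, and $|F|_r\les Ar^{2-3\e}$. Let $b_n\in\R^4$ minimize $e_n=r_n^{-1}W(g^o-b_n\cdot x;r_n)$. An odd solution of the heat equation is linear up to terms of parabolic order three. So Lemma \ref{lin} and \eqref{lam} give
$$e_{n+1}\le\tfrac12e_n+C\big(\la/r_n+r_n^{1/2}\big)(e_n+|b_n|)+CAr_n^{1/2},\qquad|b_{n+1}-b_n|\les e_n+e_{n+1}.$$
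The coefficients $\la/r_n+r_n^{1/2}$ have a bounded sum over $r_n\ge\la$. Hence $e_n+|b_n|\les A$, and \eqref{odd} follows.

\step3{The even part}
The function $g^e$ solves \eqref{eqh} with $G=0$ and $F=N(g)^e+z'\cdot\nabla g^o$. By the previous steps,
\begin{equation}\label{Fe}
|F|_r\les A(\la^{1-2\e}+r^{1.99}).
\end{equation}
Consider the indices with $r_n\ge\la^{1/2}$. Let $a_n\in\R$ minimize
$$y_n=W(g^e-a_n;r_n)+KAr_n^{1.99},$$
where $K=K(\theta)$ is large, and let $\eta_n=\sup_{I_{r_n}}(\la/r_n+|\la\la'|)$. An even solution of the heat equation is constant up to terms of order two. Hence
\begin{equation}\label{iter}
y_{n+1}\le\theta^{1.98}y_n+C|\log\eta_n|^{-1/2}|a_n|,\qquad|a_{n+1}-a_n|\le C(y_n+y_{n+1}).
\end{equation}
Fix a small $\kappa_0$, and say that $n$ is \emph{dominant} if $y_n\le\kappa_0|a_n|$. If $\eta_*$ is small, \eqref{iter} shows that $n+1$ is dominant when $n$ is, and that $y_{n+1}\le\theta^{1.97}y_n$ when $n$ is not. Therefore
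\begin{equation}\label{nondom}
|a_n|+y_n\les Ar_n^{1.97}\qquad\text{if $n$ is not dominant.}
\end{equation}

We now use \eqref{dM} with $\Theta=\chi_{r_n/4}$. Then $\mu(\la)=128\pi^2\la(\log(r_n/\la)+O(1))$, and the last three terms of \eqref{dM} are $O(A^2r_n^{1.99})$. The function $-H\varphi=[\Delta,\Theta]Z_0$ is $O(r_n^{-4})$, and its integral is $32\pi^2+O(\eta_n^2)$. We estimate $(g^e-a_n,\varphi)$ by interpolating $L^3$ between $L^1$ and $L^4$. For $s,s'\in I_{r_n/2}$ this gives
\begin{equation}\label{local}
\mu(\la(s'))-\mu(\la(s))=32\pi^2a_n(s'-s)+r_n^2\,O\big(y_n+y_n^{1/9}|a_n|^{8/9}+\eta_n|a_n|\big).
\end{equation}

\step4{Use of the positivity of $\la$}
Assume that $t+1\le T$. If $n$ is dominant, we take $s=t$ and $s'=t-\operatorname{sign}(a_n)r_n^2/8$ in \eqref{local}. Since $\mu\ge0$, we obtain $|a_n|r_n^2\les\la|\log\la|$. With \eqref{nondom}, this gives $W(g^e;r)\les Ar^{1.97}+\la^{0.492}$ for $r\ge\la^{1/4}$. From $r=\la^{1/4}$ down to $r=\la$ we iterate as in Step 1, using \eqref{Fe}. This costs at most a factor $\la^{-\e}$, and \eqref{even} follows.
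\end{proof}

\subsection{The two blow up regimes}

\begin{proposition}\label{dich}
Let $u$ carry a bubble of radius $R$ on $(T-R^2,T)$, with $\la\to0$ at $T$, and let $u$ be bounded for $|x-z|\ge R/8$. Then either \eqref{law} and \eqref{profile} hold, or $u$ is \emph{degenerate}:
\begin{equation}\label{deg}
\la(t)\les_R(T-t)^{1.9},\qquad\sup_{T-r^2<t<T}r^{-4}\|g(t)\|_{L^1(B_r)}\les_Rr\quad(r\le R).
\end{equation}
\end{proposition}

\begin{proof}
We rescale to $R=1$ and use the previous proof with windows centered at $T$. If no index is dominant, \eqref{deg} follows from \eqref{odd}, \eqref{nondom} and \eqref{local}. We assume from now on that all large $n$ are dominant.

\step1{The speed}
By \eqref{rough} and \eqref{lam}, $\eta_n\les r_n^{1/2}$. So \eqref{iter} gives
\begin{equation}\label{slow}
y_n+|a_{n+1}-a_n|\les n^{-1/2}|a_n|,\qquad\log|a_n|=O(\sqrt n).
\end{equation}
Let $\tau=T-t$ and $\ell=|\log\tau|$, and choose $n$ with $r_{n+1}\le2\sqrt\tau<r_n$. Apply \eqref{local} between $t$ and $T$. We find first that $a_n<0$ and $\log\la=-\ell+O(\sqrt\ell)$, and then that
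$$\la(t)=-\frac{a_n\tau}{2\ell}\big(1+O(\ell^{-1/18})\big).$$
By \eqref{odd}, $z(t)$ has a limit $x^*$, and $|z(t)-x^*|\les\tau^{2-\e}=o(\la)$. Let $\Gamma(t)=(e^{\tau\Delta}u(t))(x^*)$. By \eqref{odd} and \eqref{slow}, $\Gamma=a_n(1+O(\ell^{-1/2}))$. Since $|(Q_\la+g)^3-Q_\la^3|\les Q_\la^2\s^{-\e}+\s^{-3\e}$,
$$\Gamma'=(e^{\tau\Delta}u^3(t))(x^*)=\frac{32\pi^2\la}{(4\pi\tau)^2}+O(\tau^{-1/2})=-\frac\Gamma{\tau\ell}\big(1+O(\ell^{-1/18})\big).$$
Thus $\frac d{d\ell}\log|\ell\,\Gamma|=O(\ell^{-19/18})$, and $\ell\,\Gamma\to-2c$ for some $c>0$. This is the law for $\la$ in \eqref{law}.

\step2{The asymptotic profile}
Away from $x^*$, $u$ is bounded and $\pa_tu\in L^2_{t,x}$ solves a heat equation with bounded potential. So $\pa_tu$ and $\Delta u$ are bounded in $L^2$ there, and $\nabla u(t)$ converges in $L^2$ there. Near $x^*$, \eqref{rough} gives $\limsup_{t\to T}\|\nabla g\|_{L^2(B_r)}\les r^{1-\e}$. This proves the convergence in \eqref{law}.

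On the region $|x-x^*|\sim r_n$, $\tau\les r_n^2$, the function $u$ is bounded, and the mean of $|u-a_n|$ is $O(n^{-3/2})$. Interior estimates give $|u^*-a_n|+r_n^2|\nabla^2u^*|\les n^{-3/2}$ for $|x-x^*|\sim r_n$. Since $a_n\sim-c/|\log r_n|$ and $\sum n^{-3}<\infty$, we obtain \eqref{profile}.
\end{proof}

\section{Description of the threshold solutions}\label{s3}

\subsection{Choice of the data}
Let $\Sigma^+$ be the set of $u_0\in\Sigma$ such that $u_0\ge\underline u_0$ for some $\underline u_0\in\cB$. It is open in $\Sigma$, because for $v_0$ close to $u_0$
\begin{equation}\label{under}
\underline v_0:=v_0-(u_0-\underline u_0)\in\cB .
\end{equation}
The set $\Sigma^+\cup(-\Sigma^+)$ is dense in $\Sigma$. Indeed, let $u_0\in\Sigma$, and let $f\in\cB$ be close to $u_0$. Then $\max(f,u_0)$ and $\min(f,u_0)$ are close to $u_0$ in $\dot H^1$. By comparison they are not both in $\cB$. So one of the two segments which join them to $f$ meets $\pm\Sigma^+$. It is therefore enough to work in $\Sigma^+$.

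The energy is nonnegative on $\cB$, hence on $\overline\cB$. So $E_\infty(u_0)=\inf_{t<T(u_0)}E(u(t))$ is nonnegative and upper semicontinuous on $\Sigma$. By Baire's theorem, the set
$$\cG=\{u_0\in\Sigma^+:\ E_\infty|_\Sigma\text{ and }T|_\Sigma\text{ are continuous at }u_0\}$$
is dense in $\Sigma^+$.

\subsection{Decomposition into bubbles}

\begin{lemma}\label{PS}
For every solution and $s<t$,
$$\|E'(u(t))-e^{(t-s)\Delta}E'(u(s))\|_{\dot H^{-1}}\les\sup_{[s,t]}\|u\|_4^2\ \|\pa_tu\|_{L^2((s,t)\times\R^4)}.$$
\end{lemma}

\begin{proof}
By Duhamel's formula, the difference tested against $f\in\dot H^1$ equals
$$\int_0^{t-s}\big(u^3(t)-u^3(t-\tau),\Delta e^{\tau\Delta}f\big)d\tau-\big(u^3(t)-u^3(s),e^{(t-s)\Delta}f\big).$$
We have $\|u^3(t)-u^3(t-\tau)\|_1\les\sup\|u\|_4^2\int_{t-\tau}^t\|\pa_tu\|_2$. We conclude by Hardy's inequality in $\tau$ and the bound
\[\sup_\tau\tau\|e^{\tau\Delta}f\|_\infty^2+\int_0^\infty\tau^2\|\Delta e^{\tau\Delta}f\|_\infty^2d\tau\les\|\nabla f\|_2^2.\qedhere\]
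\end{proof}

\begin{lemma}\label{multi}
Let $u_0\in\cG$ and $T=T(u_0)$. There are $k=k(u_0)\ge1$ and $u^*\in\dot H^1$, with $u^*=0$ if $T=\infty$, such that $E_\infty(u_0)=E(u^*)+kE(Q)$ and the following holds. For each small $\eta>0$ there are $t_\eta<T$ and a neighborhood $\cO$ of $u_0$ such that every solution $v$ with $v_0\in\Sigma\cap\cO$ satisfies on $J=[t_\eta,T(v_0))$
\begin{equation}\label{kb}
\Big\|v-u^*-\sum_{j=1}^kQ_{p_j}\Big\|_{\dot H^1}+\max_{i\ne j}\frac{\la_i\la_j}{d_{ij}^2}+\|\pa_tv\|_{L^2(J\times\R^4)}\le\eta .
\end{equation}
The $p_j$ are $C^1$, $|p_j'|\les\|\pa_tv\|_2$, and $g_j=v(\cdot+z_j)-Q_{\la_j}$ satisfies the orthogonality conditions. Moreover,
\begin{equation}\label{lower}
\la_j\le\eta,\quad v\ge-C_0\quad\text{if }T<\infty;\qquad|p_j|\les\eta\sqrt t,\quad v\ge-\eta/\sqrt t\quad\text{if }T=\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $v_n(0)\to u_0$ in $\Sigma$, and let $t_n\to T$ with $t_n<T(v_n(0))$. Since $u_0\in\cG$, the dissipation of $v_n$ after a time $s<T$ tends to $E(u(s))-E_\infty(u_0)$. This is small for $s$ close to $T$.

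Fix such an $s$. Let $t\geq s$ be a time at which $\Lambda=\|v_n(t)\|_4$ equals $\sup_{[s,t]}\|v_n\|_4$. We have $\|\nabla v_n(t)\|_2\les1+\Lambda^2$ and $(E'(v_n),v_n)=2E(v_n)-\frac12\Lambda^4$. So Lemma \ref{PS} gives $\Lambda^4\les1+(C_s+o(1)\Lambda^2)(1+\Lambda^2)$, where $o(1)$ is small with the dissipation. Hence the $v_n$ are uniformly bounded in $\dot H^1$ after the time $s$.

If $T<\infty$, $u(t)$ has a limit $u^*$ in $u(s)+L^2$, and $f_n=v_n(t_n)-u^*\to0$ in $L^2+L^4$. Lemma \ref{PS} with $s\to T$ shows that $E'(v_n(t_n))$ converges in $\dot H^{-1}$. Its limit must be $E'(u^*)$. As $u^*f_n(u^*+f_n)\to0$ in $L^{4/3}$, we get $E'(f_n)\to0$. If $T=\infty$, Lemma \ref{PS} gives $E'(f_n)\to0$ for $f_n=v_n(t_n)$.

Comparison with the solutions issued from \eqref{under} gives the lower bounds in \eqref{lower}, and $\|(f_n)_-\|_4\to0$. Thus (F4) applies to $f_n$. The number $k$ is determined by $E_\infty(u_0)=E(u^*)+kE(Q)$. It is not zero, since otherwise $u$ would extend beyond $T$ or decay. If $T<\infty$, the scales tend to zero because $f_n\to0$ in $L^2+L^4$.

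The sequences were arbitrary and $T$ is continuous at $u_0$, so \eqref{kb} follows. In the frame of one bubble the other terms are weakly small. The implicit function theorem then gives the orthogonality conditions, and $|p_j'|\les\|\pa_tv\|_2$ as in \eqref{mod2}. Integrating this bound and increasing $t_\eta$ completes \eqref{lower}.
\end{proof}

If such a solution $v$ blows up in finite time, the $p_j$ have limits, and by (F2) at least one $\la_j$ tends to zero. We say that this bubble \emph{collapses}.

\subsection{The threshold is a graph}
Let $\Phi(x)=e^{-|x|^2}$.

\begin{lemma}\label{graph}
Let $u_0\in\cG$ and let $\eta$ be small. Two distinct solutions which satisfy \eqref{kb} up to their life times, with $\la_j\le\eta$ if $T<\infty$, cannot have ordered data. Near $u_0$,
$$u_0+h+s\Phi\in\Sigma\iff s=\gamma(h),$$
where $\gamma$ is continuous and $\gamma(0)=0$. This point is in $\cB$ if $s<\gamma(h)$, and outside $\overline\cB$ if $s>\gamma(h)$.
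\end{lemma}

\begin{proof}
Let $u\le v$ be two such solutions, so that $w=v-u>0$ for $t>0$. Each bubble of $u$ forces a bubble of $v$ with comparable scale, at a distance comparable to this scale at most. Both solutions have $k$ well separated bubbles, so this correspondence is a bijection. Hence they have the same life time. Since $|p_j'|\les\|\pa_tu\|_2$, some bubble $(\la,z)$ of $u$ satisfies $\int^{T}\la^{-2}dt=\infty$.

Rescale so that $(\la,z)=(1,0)$ at a given time. We have $\pa_tw\ge\Delta w+3\min(u_+,Q)^2w$. As $\eta\to0$, this potential tends to $3Q^2$ in $L^q_{\rm loc}$ for every $q<\infty$. On a large ball $H$ has a negative Dirichlet eigenvalue. So, for a fixed large $K$ and small $\eta$, the quantity $\la\min_{B_\la(z)}w$ doubles during a time $K\la^2$. This happens infinitely often, which contradicts the bound on $\|w\|_4$.

By \eqref{under} and comparison, near $u_0$ both $\cB$ and $\overline\cB$ are preserved when we subtract a small positive multiple of $\Phi$. We have just seen that a line in the direction $\Phi$ meets $\Sigma\cap\cO$ at most once. So $u_0-s\Phi\in\cB$ and $u_0+s\Phi\notin\overline\cB$ for all small $s>0$. These are open conditions, and the remaining claims follow.
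\end{proof}

\section{Interaction of the bubbles}\label{s4}

In this section $v$ is as in Lemma \ref{multi}, and $\eta$ is small depending on $u_0$. If $k\ge2$ we put $d(t)=\min_{i\ne j}d_{ij}(t)$.

\subsection{The closest pairs}
We first show that two nearby positive bubbles must dissipate energy.

\begin{lemma}\label{pair}
Let $k\ge2$, $d=d(t)$ and $J=(t-d^2,t+d^2)\subset[t_\eta,T(v_0))$, with $d\le\eta$ if $T<\infty$. Assume that $v\ge-\kappa/d$ on $J$, where $0<\kappa\le\eta$, and let $D=\int_J\|\pa_tv\|_2^2$. If $d_{ij}(t)\le2d$, then for $l=i,j$ the parameters $p_l$ define a bubble of radius $\theta d$ on $I_{\theta d}(t)$, where $\theta=\theta(k)>0$, and
\begin{equation}\label{amp}
\la_l/d+d\,W(g_l;\theta d)\les(\kappa^2+D|\log\kappa|)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We normalize $t=0$, $d=1$, $z_i(0)=0$ and $\la_i(0)\le\la_j(0)$. By \eqref{kb}, $\la_i$ is small. The other bubbles and their gradients are bounded on $B_{1/2}$. So $p_i$ defines a bubble of a small fixed radius $\theta$. We claim that
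$$\beta:=\la_j(0)+\|v(0)\|_{L^1(B_3)}\les(\kappa^2+D|\log\kappa|)^{1/2}.$$
The claim with $\kappa=\eta$ shows that $\la_j$ is small as well, so $p_j$ also defines a bubble. Then \eqref{amp} follows, because on $J$ the function $v$ varies by $O(\sqrt D)$ in $L^2$ and the parameters vary by $O(\sqrt D)$.

Suppose that the claim fails along a sequence with $\eta\to0$ and $\kappa^2+D|\log\kappa|=o(\beta^2)$. Let $\bar v$ be the mean of $v$ over $J$. The functions $(\bar v+\kappa)/\beta$ are nonnegative and bounded in $L^1(B_3)$. They are superharmonic up to a source which tends to zero in $L^2+L^\infty$. So, along a subsequence and uniformly on $J$, $v/\beta$ converges in $L^1_{\rm loc}(\R^4)$ to a superharmonic function $U\ge0$. We have $\lim\la_j/\beta+\int_{B_3}U=1$. The bubble $j$ gives the measure $-\Delta U$ a mass at least $c\lim\la_j/\beta$ outside the origin.

Next, $g_i/\beta\to U_0=U-8(\lim\la_i/\beta)|x|^{-2}$, and \eqref{rough} gives $|U_0|\les|x|^{-\e}$ near the origin. Thus $U_0$ is obtained from $U$ by removing the atom of $-\Delta U$ at the origin. By the Riesz decomposition, $U_0$ is nonnegative and superharmonic. If it were zero, we would get $\la_i\le\la_j=o(\beta)$ and then $U=0$, which is impossible. Hence $U_0\ge c>0$ near the origin.

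By \eqref{nondom}, a fixed index $n$ is therefore dominant for the bubble $i$, with $|a_n|\gtrsim\beta$. By \eqref{local} there is $s\in J$ such that
$$\beta\les|\la_i(s)-\la_i(0)|\,L,\qquad L=|\log\max(\la_i(s),\la_i(0))|.$$
As $\la_i\to0$ and $\la_i\les\beta$, we get $\beta\to0$ and $L\sim|\log\beta|\le|\log\kappa|$. We now compare $v(s,\cdot+z_i(s))$ with $v(0)$ on $B_{1/L}$, using \eqref{rough}:
$$\sqrt D\gtrsim\|Q_{\la_i(s)}-Q_{\la_i(0)}\|_{L^2(B_{1/L})}-C\beta L^{-2+\e}\gtrsim\beta L^{-1/2}.$$
This contradicts $D|\log\kappa|=o(\beta^2)$.
\end{proof}

\begin{lemma}[No collision]\label{nocoll}
Let $u_0\in\cG$ and $k\geq2$. If $T<\infty$, the $k$ centers of $u$ converge to distinct points. If $T=\infty$, then $d(t)=o(\sqrt t)$ as $t\to\infty$, uniformly for the global solutions issued from $\Sigma\cap\cO$.
\end{lemma}

\begin{proof}
By \eqref{amp}, $d=|z_i-z_j|$ for every closest pair. Then \eqref{odd} gives, for almost every $t$,
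$$|d'|/d\les\kappa^2/d^2+\mathcal D(t)|\log\kappa|,\qquad\mathcal D=D/d^2 .$$
The function $d$ is almost constant on each window $J$. So $\int\mathcal D\,dt\les\eta^2$ by Fubini's theorem.

Suppose that $T<\infty$ and $d\to0$. Then $d\les\eta\sqrt{T-t}$, so the windows are allowed, and we take $\kappa=C_0d$. Gronwall's lemma bounds $|\log d|$, which is a contradiction. If $T=\infty$, we take $\kappa=2\eta d/\sqrt t$. Then $\ell=|\log\kappa|$ satisfies $\ell'\ge(\frac12-C\eta^2)t^{-1}-C\mathcal D\ell$. Hence $\ell\ge\frac13\log(t/2t_\eta)$.
\end{proof}

\subsection{Finite time blow up}

\begin{proposition}\label{finite}
The set $\{u_0\in\cG:\ T(u_0)<\infty\}$ is dense in $\Sigma^+$.
\end{proposition}

\begin{proof}
Otherwise $T=\infty$ at all points of $\cG$ near some $u_0\in\cG$. Fix a small $b>0$, and let $\Phi_R=R^{-1}\Phi(\cdot/R)$. As $R\to\infty$, choose data in $\cG$ of the form
$$v_R(0)=u_0\pm b\Phi_R+\gamma_R\Phi+o_{\dot H^1}(1),\qquad\gamma_R=\gamma(\pm b\Phi_R).$$
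We take the sign $-$ if $k=1$ and the sign $+$ if $k\ge2$. The solutions $v_R$ are global. Let $\gamma$ be a limit point of $\gamma_R$, and let $u^\gamma$ be issued from $u_0+\gamma\Phi$. By (F1), $v_R-u^\gamma\mp b\Phi_R\to0$ in $\dot H^1$ on compact time intervals, along the subsequence. So $u^\gamma$ satisfies \eqref{kb} with $2\eta$, and Lemma \ref{graph} gives $\gamma=0$. Thus $\gamma_R\to0$.

\step1{One bubble does not survive in a negative background}
Let $k=1$. Fix $t_3$ so large that $u$ satisfies \eqref{kb} and \eqref{lower} with $\eta=b^2$ for $t\ge t_3$. For large $R$ we have $E_\infty(v_R(0))=E(Q)$, $E(v_R(t_3))\le E(Q)+Cb^2$ and $\|E'(v_R(t_3))\|_{\dot H^{-1}}\les b$. By Lemma \ref{PS} and (F3), $v_R$ satisfies $\|\nabla g\|_2\les b$ and $\la\les b\sqrt t$ for all $t\ge t_3$.

We rescale to $R=1$ and use \eqref{defM} with $\Theta=e^{-|x|^2/4(1-t)}$. At the time $2t_3/R^2$ we have $g=-b\Phi+O_{L^4}(b^2)$ and $\la=o(1)$, so $M\le-cb$. We apply \eqref{rough} and \eqref{odd} with radius $\sqrt t/2$ and $A\les b$, and use $\|g\|_4\les b$ for $|x|\gtrsim\sqrt t$. Since $\pa_t\mu\le0$, \eqref{dM} and \eqref{gauss} give
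$$M'\le Cb^2\Big(\frac1{1-t}+\frac{\log(2/t)}{\sqrt t}\Big).$$
Hence $M(1-b)\le-cb+Cb^2|\log b|$. On the other hand $\mu\ge0$, so $M(1-b)\ge-\|g\|_4\|\varphi\|_{4/3}\ge-Cb^{3/2}$. This is impossible for small $b$.

\step2{A close pair does not survive in a positive background}
Let $k\ge2$. Consider the solution issued from $\underline v_R(0)=\underline u_0+b\Phi_R+o(1)$, as in \eqref{under}. At a fixed large time it is close in $L^4$ to $b\Phi_R$. By (F1), its rescaling by $R$ converges, locally uniformly for positive times, to the positive solution issued from $b\Phi$. So $v_R\ge c/R$ on $[R^2,2R^2]\times B_{2R}$, with $c=c(b)>0$. By the maximal inequality there is $t_*\in[R^2,2R^2]$ such that $\int_{|t-t_*|<s}\|\pa_tv_R\|_2^2\le s/R^2$ for all $s\le R^2/2$.

We translate and rescale so that $t_*=0$, $d(0)=d_{ij}(0)=1$ and $z_i(0)=0$. We still write $R$ for the rescaled length. It tends to infinity by Lemma \ref{nocoll}. Let $\tau=R^{1/10}$. On $[-2,\tau+2]$ the parameters move by $O(\tau/R)$. So Lemma \ref{pair} applies to the pair $(i,j)$ on $[0,\tau]$, and bounds the left side of \eqref{amp} by $C\beta$, where
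$$\beta=R^{-1}(\tau\log R)^{1/2}.$$
Let $\Theta=\chi_r$ for a small fixed $r$. We integrate \eqref{dM} for the bubble $i$, and replace $Z_0$ and $Q_\la/\la$ by $8|x|^{-2}$ on the support of $\nabla\Theta$. Since $(|x|^{-2},[\Delta,\Theta]|x|^{-2})=0$, we obtain
$$\int_0^\tau\big(v,[\Delta,\Theta]|x|^{-2}\big)dt=O\big(\beta\log R+\tau\beta^2+\beta\tau^2/R\big)=O(\beta\log R).$$
The function $\psi=|x|^{-2}e^{-|x|^2/4(\tau-t)}$ solves the backward heat equation for $x\ne0$, and it vanishes there at $t=\tau$. Replacing $|x|^{-2}$ by $\psi$ in the last integral costs $O(\beta\log\tau)$. But testing \eqref{eq} against $(1-\Theta)\psi$ gives
$$\int_0^\tau(v,[\Delta,\Theta]\psi)\,dt=\big(v(0),(1-\Theta)\psi(0)\big)+\int_0^\tau\big(v^3,(1-\Theta)\psi\big)dt\gtrsim\frac\tau R,$$
because $v(0)\ge c/R$ on $B_R$ and $v\ge-1/R$ everywhere. This contradicts $\beta\log R=o(\tau/R)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

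Let $\bar u_0\in\cG$ with $T=T(\bar u_0)<\infty$. By Lemma \ref{nocoll}, its $k$ bubbles collapse at distinct points $x_j$. By Lemma \ref{multi} and (F2), we can choose $R$, and then $\cO$, so that the following holds. Every solution $v$ issued from $\Sigma\cap\cO$ satisfies $|T(v_0)-T|<R^2$. On $(T-3R^2,T(v_0))$ it carries a bubble of radius $R$ near each $x_j$, and it is uniformly bounded at a distance at least $R/8$ from the centers.

Given $t_0$, let $Y^j$ and $Z_0^j$ be the functions $Y$ and $Z_0$ with the scale and the center of the $j$th bubble of $\bar u(t_0)$. We prove the next result in Section \ref{s6}.

\begin{proposition}[Difference of two threshold solutions]\label{diff}
Fix $t_0<T$ close to $T$. There are $\vartheta,c>0$ such that, after reducing $\cO$, the following holds. Let $u,v$ be issued from $\Sigma\cap\cO$, with life times $T_u,T_v$, and assume that all their bubbles collapse. Assume also that
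\begin{equation}\label{data}
\Big\|v(t_0)-u(t_0)-\alpha Z_0^1-\sum_ja_jY^j\Big\|_{\dot H^1}\le\vartheta X_0,\qquad X_0=|\alpha|+\sum_j|a_j|>0 .
\end{equation}

{\rm(i)} Then $\alpha\ne0$.

{\rm(ii)} If $k=1$, $\alpha>0$ and $v$ is degenerate, then $T_v-T_u\ge c\,\alpha^{2/3}$.
\end{proposition}

Let $\mathcal U$ be a nonempty open subset of $\Sigma^+$. It is enough to find a nonempty open subset of $\mathcal U$ on which the conclusions of Theorem \ref{main} hold. Using Proposition \ref{finite}, we choose $\bar u_0\in\cG\cap\mathcal U$ with $T<\infty$, and with $k$ minimal among such points. Let $\mathcal L$ be the differential at $\bar u_0$ of the map $u_0\mapsto u(t_0)$. It has dense range by Lemma \ref{dense}.

\step1{There is only one bubble}
Suppose that $k\ge2$. Choose $h_1,h_2$ with $\|\mathcal Lh_j-Y^j\|_{\dot H^1}<\vartheta/4$. The odd function $\gamma(h)-\gamma(-h)$ vanishes somewhere on each small circle of $\operatorname{span}(h_1,h_2)$. This gives two points $\bar u_0\pm h+\gamma(h)\Phi$ of $\Sigma$ with difference $2h$. The flow is $C^1$, so they satisfy \eqref{data} with $\alpha=0$ and with strict inequality. This remains true when we replace them by very close points of $\cG$. By the minimality of $k$, all the bubbles of these two solutions collapse. This contradicts Proposition \ref{diff}(i).

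Hence $k=1$. The bubble of every solution issued from $\Sigma\cap\cO$ then collapses, and Proposition \ref{dich} applies to it.

\step2{Lipschitz regularity}
Choose $h_1,h_2$ such that $\mathcal Lh_1$ and $\mathcal Lh_2$ are within $\vartheta/4$ of $Y^1$ and $Z_0^1$. By Proposition \ref{diff}(i), the differences of points of $\Sigma$ near $\bar u_0$ avoid an open cone around $\pm h_1$. In particular $s\mapsto\gamma(sh_1)$ is injective, hence strictly monotone. So $\bar u_0\pm sh_1$ lie on opposite sides of $\Sigma$ for small $s>0$, and every nearby line in the direction $h_1$ meets $\Sigma$. By the cone property, $\Sigma$ is a Lipschitz graph in this direction near $\bar u_0$.

\step3{Some nearby solution is not degenerate}
For small $\theta$ let $u_0^\theta=\bar u_0+\theta h_2+s(\theta)h_1\in\Sigma$. Suppose that these data are degenerate for all $\theta\in[0,\theta_0]$. We divide this interval into $n$ equal parts and apply Proposition \ref{diff}(ii) to each of them. We obtain
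$$T(u_0^{\theta_0})-T(\bar u_0)\ge c\,n\,(\theta_0/n)^{2/3},$$
which is absurd as $n\to\infty$.

\step4{Degeneracy is a closed condition}
Let $v_n$ be degenerate, and let $v_n(0)\to v_0\in\Sigma\cap\cO$. We may assume that the life times converge to some $T'\ge T(v_0)$. If $T'=T(v_0)$, we pass to the limit in \eqref{deg}. If $T'>T(v_0)$, we apply \eqref{even} to $v_n$ at times $t<T(v_0)$ close to $T(v_0)$, with a small fixed radius; this is allowed by \eqref{lam}. We let $n\to\infty$ and then $t\to T(v_0)$. In both cases, the mean of $|v^*|$ on $B_r(x^*)$ is $O(r)$. This excludes \eqref{profile}, so $v$ is degenerate.

\medskip
By Steps 3 and 4, \eqref{law} and \eqref{profile} hold on a nonempty open subset of $\mathcal U$, on which $\Sigma$ is a Lipschitz hypersurface. By Lemma \ref{graph}, the data on one side belong to $\cB$. Those on the other side lie above a datum of this subset, so they blow up in finite time by comparison. Theorem \ref{main} is proved.\qed

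\section{Proof of Proposition \ref{diff}}\label{s6}

We may assume that $\alpha=0$ or $k=1$. The constants below do not depend on $t_0$, whereas $\vartheta$ and $\cO$ are chosen after $t_0$. We omit the index of the bubble and write $\delta f=f_v-f_u$. We put
$$w=v-u,\qquad h=g_v-g_u,\qquad\la=\max(\la_u,\la_v).$$
In $h$, each radiation is written in its own moving frame. Integrals of $h$ are taken over $B_{R/8}$.

\step1{Setting}
Let $t_1=\min(T_u,T_v)$ and
$$\tau=t_1-t,\qquad\rho=\sqrt\tau,\qquad\nu=\tau^{1/400},\qquad\tau_0=\tau(t_0),\qquad L_0=|\log\tau_0|.$$
By \eqref{lam}, the scales of a solution which blows up at $t_1$ are $O(\tau^{1-\e})$. At $t_0$ this bound holds for both solutions. Let $t_2$ be the first time at which $\la=\tau^{3/4}$ for some bubble, and let $t_2=t_1$ if there is none. By \eqref{lam}, $\la\les\tau^{3/4}$ up to the time $t_2+\tau(t_2)/2$.

We say that we work \emph{at unit scale} near $t$ when we rescale so that $\tau(t)=1$. We apply Proposition \ref{reg} first with radius $R$ and then with radius $\rho$. At unit scale, each of the two solutions satisfies, with its own $\la$ and for $r\geq\la$,
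\begin{equation}\label{unit}
\begin{gathered}
|g|\les\min(A\s^{-\e},\la^{0.49}+A\s),\qquad\|\nabla g\|_{L^2(B_r)}\les Ar^{1-\e},\qquad[g^o]_r\les Ar,\\
[g^e]_r\les\la^{0.49}+Ar^{1.97},\qquad|\la'|\les\la^{0.49},\qquad|z'|\les A\la,\qquad A+\la^{0.01}\les\nu .
\end{gathered}
\end{equation}
Here $A=\rho^{1-\e}$ and $\nu$ keep their original values.

Let $\Omega(t)$ be the union of the balls of radius $\rho$ around the centers of $u$ and $v$. We measure the difference by
\begin{gather*}
X(t)=\sum_j|\delta p_j|+\|v^3-u^3\|_{L^1(\Omega(t))},\\
X^-(t)=\Big(\frac{\tau(t)}{\tau_0}\Big)^\e X_0+\sup_{t_0\le s\le t}\Big(\frac{\tau(t)}{\tau(s)}\Big)^\e X(s),\qquad X^*(t)=X^-(t+\tau(t)/2).
\end{gather*}
These quantities scale like lengths, and they are bounded. If $t_2<t_1$, then $X(t_2)\gtrsim\tau(t_2)^{3/4}$, and \eqref{unit} gives $X\les X(t_2)$ on $[t_2,t_2+\tau(t_2)/2]$. So it suffices to estimate $X$ on $[t_0,t_2)$.

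At $t_0$ and at unit scale, \eqref{data} and the orthogonality conditions give $\delta p=(\alpha,0)+O(\la X_0)$. Using (F2) to control the translation by $\delta z$, we deduce
\begin{equation}\label{init}
X(t_0)\les X_0,\qquad h(t_0)=aY+f_0,\qquad\|\nabla f_0\|_2+\|f_0\|_4\les X_0 .
\end{equation}

\step2{The outer estimate}
Outside $\Omega(t)$ we have $u^2+v^2\les1/\rho$, which is integrable in time. Hence
$$|w(t)|\les e^{(t-t_0)\Delta}|w(t_0)|+\int_{t_0}^te^{(t-s)\Delta}\big(|v^3-u^3|\mathbf 1_{\Omega(s)}\big)ds .$$
We integrate over a ball of radius $r\le R$. The first term gives at most $CX_0\min(r^2,r^4/(t-t_0))$. The second gives at most $C\int\min(1,r^4(t-s)^{-2})X(s)\,ds$. Also $|\delta Q_\la|\les|\delta\la||x|^{-2}$, and a translation by $\delta z$ changes $v$ by $O(|\delta z|)$ in $L^2$. Therefore
\begin{equation}\label{morrey}
\sup_x\|w(t)\|_{L^1(B_r(x))}+\|h(t)\|_{L^1(B_r)}\les r^2(1+r/\rho)^{2\e}X^-(t).
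\end{equation}

\step3{The inner estimate}
For a given bubble, we call a time \emph{near} if $\frac12\le\la_u/\la_v\le2$, and \emph{far} otherwise. At a far time $\la\les|\delta\la|$. So any term which is $O(\nu\la)$ for each solution has a difference $O(\nu X)$ at such a time.

Let $t$ be a near time. We work at unit scale, with $r=\la^{0.26}$. On $I_r(t)$ the scales vary by $O(\la^{1.01})$. We take $H,Z,\Psi$ at the scale $\la_u$ and put $\xi_q=(h,\Psi_q)$. The orthogonality conditions give $|\xi|\les\la^{1.49}|\delta\la|$. The function $\tilde h=h-\xi\cdot Z$ is orthogonal to the $\Psi_q$. It solves \eqref{eqh} with
$$F+G=3\,\delta(Q_\la^2)g_v-p_v'\cdot\delta Z+3(\delta Q_\la)g_v^2-\la_u'\,\xi\cdot\pa_\la Z+\delta z'\cdot\nabla g_v+z_u'\cdot\nabla h+Vh,$$
where $|V|\les\la\s^{-2-\e}+\s^{-2\e}$. By \eqref{mod},
$$|\delta p'|\les[\tilde h]_{2\la}+\la^{-0.51}|\delta\la|.$$
By \eqref{unit}, the contributions of $\tilde h$ to the last three terms form an admissible $G$. All the other contributions are $O(\la^{-0.51}|\delta\la|)$ in $L^2(B_r)$. By \eqref{morrey}, $W(\tilde h;r)\les r^{-2}X^*$. Lemma \ref{lin} thus gives $S(\tilde h;r/2)\les r^{-2}X^*$; we use part (iii) and \eqref{init} if the window contains $t_0$. Using \eqref{morrey} outside $B_{r/2}$, we obtain
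\begin{equation}\label{inner}
\int|h|\s^{-3}\les\la^{-0.27}X^*,\qquad r^{-2}\int_{I_{r/2}}|\delta p'|\,dt\les\la^{-0.52}X^* .
\end{equation}
The near times can be covered by such windows with bounded overlap. So in time integrals we may treat $\delta p'$ as $O(\la^{-0.52}X^*)$.

At $t=t_0$, the bound on $\|\nabla\tilde h\|_2$ and \eqref{init} give $|a|/\la\les X^*/r$. Hence
\begin{equation}\label{slave}
|a_j|\les\nu X^*(t_0).
\end{equation}
Finally, on $\Omega$ we have $|v^3-u^3|\les\sum(Q_{p}^2+|x-z|^{-2\e})|w|$, where the sum is over the bubbles of both solutions. We use \eqref{morrey} for the terms $|x-z|^{-2\e}$. For the others, $\int Q_p^2|w|\les|\delta p|+\la\int|h|\s^{-3}$ at near times, and $\int Q_p^2|w|\les\la\les|\delta\la|$ at far times. Thus
\begin{equation}\label{Xp}
X\les\sum_j|\delta p_j|+\nu X^* .
\end{equation}

\step4{The law for the centers}
For each solution let $r_1=\la^{0.3}\rho^{0.7}$, $\varphi_i=\chi_{r_1}Z_i$ and $c_*=\|Z_i\|_2^2$, which does not depend on $\la$. From \eqref{eqg},
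\begin{multline*}
\frac d{dt}\big[c_*z_i+(g^o,\varphi_i)\big]=\big(c_*-(Z_i,\varphi_i)\big)z_i'+(g^o,(\pa_t-H)\varphi_i)\\
+\la'(g^o,\pa_\la\varphi_i)-z'\cdot(g,\nabla\varphi_i)+(N(g),\varphi_i).
\end{multline*}
We work at unit scale. The function $(\pa_t-H)\varphi_i$ is $O(\la r_1^{-5})$ and is supported in $B_{2r_1}$. By \eqref{unit}, the three coefficients of $p'$ are $O(\la^{1.4})$, $O(\la^{0.6})$ and $O(\la^{1-\e})$. It follows that every term is $O(\nu\la)$, and so is $(g^o,\varphi_i)$.

At near times, the differences have three sources. The variation of $\la$ in the kernels gives $O(\nu|\delta\la|)$. The variation of $p'$ gives $O(\la^{0.6-0.52}X^*)$. The variation of $g$ gives
$$O\Big(\la r_1^{-3}X^*+\la^{0.3}\int|h|\s^{-3}\Big)=O(\la^{0.03}X^*).$$
The difference of $(g^o,\varphi_i)$ obeys the same bounds. Therefore
\begin{equation}\label{dz}
|\delta z(t)-\delta z(s)|\les\nu X^*(t)\qquad\text{for }t_0\le s\le t<t_2,\quad\tau(s)\le2\tau(t).
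\end{equation}

\step5{The law for the scales}
We work at unit scale near $t$. Let $t+\la(t)^{0.6}\le t'\le t_1$, and let $\tau'=t'-s$ for $s\in[t-1,t]$, $s\geq t_0$. Since $|\la'|\les\la^{0.49}$, we have $\tau'\gtrsim\la(s)^{0.6}$. We use \eqref{defM} with $\Theta=e^{-|x|^2/4\tau'}$, multiplied by the rescaling of $\chi_{R/16}$. This cut off only adds terms which are exponentially small in $1/\rho$. Define
$$m(s;t')=\frac{\delta M-\delta z\cdot P_u}{64\pi^2},\qquad m(s)=m(s;t_1).$$
We claim that
\begin{equation}\label{volterra}
m(t;t')-m(s;t')=-\int_s^t\frac{\delta\la(s')}{t'-s'}\,ds'+O(\nu X^*(t)).
\end{equation}
We examine the terms of \eqref{dM} in turn.

(a) We have $\pa_\la\pa_t\mu=(Z_0,\pa_t\Theta\,Z_0)=-64\pi^2/\tau'+O(\la^{0.7})$. This gives the main term.

(b) By \eqref{gauss}, the next two terms add up to $(\la/\tau'+\la')(g,\pa_\la\varphi)$. The two factors are $O(\la^{0.4})$ and $O(\la^{1-\e})$. At near times their differences are $O(\la^{-0.6}X^*)$ and $O(\la^{-0.27}X^*)$. So the product contributes $O(\nu X^*)$.

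(c) The term $(3Q_\la g^2,\varphi)$ is $O(\nu\la)$. At near times its difference is $O(\nu|\delta\la|+\la^{0.49}\int|h|\s^{-3})$.

(d) For $(g^3,\varphi)$, we pair $g_v^3-g_u^3$ with the function $\varphi$ of larger scale. At all times, \eqref{morrey} gives
$$|\delta(g^3,\varphi)|\les\int(\la^{0.98}+A^2\s^2)|h|\s^{-2}\Theta+A^3|\delta\la|\les\nu X^* .$$

(e) We write $\delta(z'\cdot P)=(\delta z\cdot P_u)'-\delta z\cdot P_u'+z_v'\cdot\delta P$. We have $|P|\les A$, and $|\delta P|\les X^*/\la$ at near times. So $|z_v'\cdot\delta P|\les\nu X^*$ at all times. Finally, for each solution,
$$-P'=(g^o,(\pa_t-H)\nabla\varphi)+\la'(g^o,\pa_\la\nabla\varphi)+\big(z'\cdot\nabla(Q_\la+g)+N(g)^o,\nabla\varphi\big).$$
Here $|(\pa_t-H)\nabla\varphi|\les\la^2\s^{-7}$, $|\pa_\la\nabla\varphi|\les\la\s^{-5}$ and $|N(g)^o|\les(\la\s^{-2-\e}+\s^{-2\e})|g^o|$. The bounds $[g^o]_r\les Ar$ and $|z'|\les A\la$ give $|P'|\les A$. This proves \eqref{volterra}.

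\smallskip
We now invert this relation. Take $t'=t+\la(t)^{0.6}$ and $s=\max(t_0,t-1)$, and let $L=|\log\la(t)|$. At unit scale $L\ge L_0/4$. We have $\pa_\la\mu=64\pi^2\log(\tau'/\la^2)+O(1)$. At the time $t$, each term $(g^e,\varphi)$ is $O(\la^{1.09})$. If $t$ is near, their difference is $O(\la^{0.3-0.27}X^*)$. Hence
$$m(t;t')=(1.4L+O(1))\,\delta\la(t)+O(\nu X^*).$$
Next, $|m(s;t')|\le|m(s)|+CX^-(s)$. For $s=t-1$ this follows from \eqref{morrey}. For $s=t_0$ it follows from \eqref{init}, which gives
\begin{equation}\label{m0}
m(t_0;t')=\alpha\log\frac{t'-t_0}{\la(t_0)^2}+O(X_0).
\end{equation}
The kernel in \eqref{volterra} has mass at most $0.6L+1$. Since $0.6/1.4<\frac12$, we conclude that
\begin{equation}\label{diag}
|\delta\la(t)|\le\frac12\sup_{[s,t]}|\delta\la|+\frac C{L_0}\big(|m(s)|+X^-(t)+\nu X^*(t)\big),\qquad s=\max(t_0,t-\tau(t)).
\end{equation}

\step6{Upper bound and proof of {\rm(i)}}
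Let $\|f\|=\sup_{[t_0,t_2)}(\tau/\tau_0)^\e|f|$, $m_0=m(t_0)$ and $\bar X=X_0+\|X\|$. By Step 1, $\|X^*\|\les\bar X<\infty$. We sum \eqref{dz}, and \eqref{volterra} with $t'=t_1$, over dyadic intervals of $\tau$. Then we use \eqref{diag}. This gives
$$\|\delta z\|\les X_0+\nu(t_0)\bar X,\qquad\|m\|\les|m_0|+\bar X,\qquad\|\delta\la\|\les(|m_0|+\bar X)/L_0 .$$
We insert these bounds in \eqref{Xp}, and use \eqref{slave} and \eqref{m0}. We find
$$\bar X\les\frac{|\alpha|}{L_0}\log\frac{\tau_0}{\la(t_0)^2}+\big(\nu(t_0)+L_0^{-1}\big)\bar X .$$
For $t_0$ close to $T$ the last term is absorbed. If $\alpha=0$, we get $X_0=0$, which proves (i). If $k=1$ and $\alpha>0$, we get from \eqref{m0}
\begin{equation}\label{upper}
m_0\ge\alpha,\qquad\bar X\les m_0/L_0 .
\end{equation}

\step7{Lower bound}
Let $k=1$ and $\alpha>0$. Since $2\e<1/400$, \eqref{upper} gives
$$\nu X^*(t)\les\mathcal E(t):=\frac{m_0}{L_0}\Big(\frac\tau{\tau_0}\Big)^\e .$$
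By \eqref{dz}, $\delta z$ has a limit $\beta$ at $t_2$, with $|\beta|\les m_0/L_0$ and $|\delta z-\beta|\les\mathcal E$. We replace $v$ by $v(\cdot+\beta)$. This does not change $h$ or $\delta\la$. It changes $m_0$ by $O(|\beta|)$, and $w(t_0)$ by $O(|\beta|)$ in $L^2$. So all the previous estimates hold with $X_0+|\beta|$ in place of $X_0$. We now have $|\delta z|\les\mathcal E$, and \eqref{Xp} becomes $X\les|\delta\la|+\mathcal E$.

Let $\Lambda(t)=\sup_{[t_0,t]}\tau^{-\e}|\delta\la|$ and $\mathcal M(t)=\sup_{[t_0,t]}\tau^{-\e}|m|$. By \eqref{diag},
$$\Lambda\le(2^{\e-1}+C/L_0)\Lambda+C\mathcal M/L_0,$$
so $\Lambda\les\mathcal M/L_0$. Then \eqref{volterra} gives
$$|m(t)-m(s)|\les L_0^{-1}\tau(t)^\e\mathcal M(t)\qquad\text{for }s\le t,\quad\tau(s)\le2\tau(t).$$
Define $s_n$ by $\tau(s_n)=2^{-n}\tau_0$. Suppose that $\mathcal M(s_n)\le2\tau(s_n)^{-\e}m(s_n)$, which is true for $n=0$. Then $m=m(s_n)(1+O(1/L_0))$ on $[s_n,s_{n+1}]$. For large $L_0$, $\tau^{-\e}m$ therefore increases from $s_n$ to $s_{n+1}$, and the hypothesis holds for $n+1$. By induction,
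\begin{equation}\label{lowerm}
m(t)\ge\tfrac12m_0(\tau/\tau_0)^\e\qquad\text{on }[t_0,t_2).
\end{equation}

\step8{Proof of {\rm(ii)}}
We return to the original variables. For $t'=t_1$ we have $|(g,\varphi)|\les\tau^{1-\e}$, $|\delta z\cdot P_u|\les\mathcal E$, and $\mu(\la)\sim\la\log(\rho/\la)$. So \eqref{lowerm} gives
\begin{equation}\label{last}
c\,\alpha\tau^\e\le\mu(\la_v)-\mu(\la_u)+C\tau^{1-\e}\les\tau^{3/4}|\log\tau|\qquad\text{on }[t_0,t_2).
\end{equation}
This forces $t_2<t_1$, and $\alpha\les\tau(t_2)^{0.74}$. At $t_2$, one scale equals $\tau^{3/4}$. The other is $O(\tau^{1-\e})$ and belongs to the solution which blows up at $t_1$. The sign in \eqref{last} shows that $\la_v(t_2)=\tau^{3/4}$ and $t_1=T_u$. If $v$ is degenerate, \eqref{deg} gives $\tau^{3/4}\les(\tau+T_v-T_u)^{1.9}$ at $t_2$. Since $\tau\le\tau_0$ is small, we get
$$T_v-T_u\gtrsim\tau(t_2)^{0.4}\gtrsim\alpha^{2/3}.$$
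Proposition \ref{diff} is proved.\qed

\appendix
\section{Linear estimates}

\subsection{Coercivity of $H$}
The radial version of the next lemma, with a sharper weight, is in \cite{S}.

\begin{lemma}\label{coer}
If $f\in H^2$ has compact support and $(f,\Psi_q)=0$ for all $q$, then $\|f\|_\cH\les\|Hf\|_2$.
\end{lemma}

\begin{proof}
Take $\la=1$. Hardy's inequalities give $\|f\|_\cH\les\|\Delta f\|_2+\|f\|_{L^2(B_1)}$, and $f\mapsto Q^2f$ is compact from $\cH$ to $L^2$. If the lemma fails, a weak limit gives $f\ne0$ with $\|f\|_\cH<\infty$, $\nabla f\in L^4$, $Hf=0$ and $(f,\Psi_q)=0$. Since $Q^2f\in L^{4/3}$, $f$ is the sum of a constant and an element of $\dot H^1$. The spherical mean of $f$ is a regular radial solution, hence a multiple of $Z_0$. So the constant is zero, and (F3) gives $f=0$, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lin}}
We rescale to $r=1$.

\step1{Localization}
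Let $\zeta_1(t)$ be a cut off supported in the uncut window and equal to $1$ on $I_{1/2}$. Put $\tilde\zeta=\zeta_1\zeta$, $f=\tilde\zeta^4h$ and $\tilde c=\zeta_1^4c$. Then $\pa_tf+Hf=\zeta^4\tilde c\cdot Z+\mathcal R$, where $\mathcal R$ is the sum of $\tilde\zeta^4(F+G)$ and the commutators. Interpolating on balls of radius $\kappa\tilde\zeta$, we find for small $\kappa>0$
$$\|\tilde\zeta^2h\|_2+\|\tilde\zeta^3\nabla h\|_2\le C\kappa\|\nabla^2f\|_2+C_\kappa\|h\|_{L^1(B_1)}.$$
Let $\mathcal F(t)=\|F\|_{L^2(B_1)}+\|h\|_{L^1(B_1)}$. Using the admissibility of $G$, and differentiating $(f,\Psi_q)=0$, we get
$$\|\mathcal R\|_2\le C(\eta+\kappa)\|f\|_\cH+C_\kappa\mathcal F,\qquad|\tilde c|\les\|f\|_\cH+\|\mathcal R\|_2 .$$

\step2{Proof of {\rm(i)} and {\rm(iii)}}
Let $K=\eta^{-1/2}$ and $H_K=-\Delta-3\chi_{K\la}Q_\la^2$. We have $|\pa_t(\chi_{K\la}Q_\la^2)|\les\eta K\la\s^{-5}$, and
$$\|(H_K-H)f\|_2+|((H_K-H)f,\zeta^4Z)|\les K^{-3/2}\|f\|_\cH,\qquad|(Hf,\zeta^4Z)|\les\|f\|_1 .$$
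For small $\kappa$ and $\eta$, Lemma \ref{coer} therefore gives
\begin{equation}\label{energy}
\frac d{dt}(H_Kf,f)+c\|f\|_\cH^2\le C\mathcal F^2 .
\end{equation}
By Hardy's inequality, for a large universal $K_0$,
$$\|\nabla f\|_2^2\le2(H_Kf,f)+C\mathcal J,\qquad\mathcal J=\la^{-2}\int\chi_{K_0\la}f^2\les\la^2\|f\|_\cH^2 .$$
The equation gives $|\mathcal J'|\les\|f\|_\cH^2+\mathcal F^2$.

At the right end of the window, $\mathcal J\to0$ along a sequence. This is clear if the window is not cut. If it is cut at $T$, it follows from $\la^2\les T-t$ and $f\in L^2_t\cH$. At the left end, $f=0$ in case (i). In case (iii), $(HY,Y)<0$ gives $(H_Kf,f)\le C\|\nabla(\zeta^4f_0)\|_2^2$ there, whatever the value of $a$. Integrating \eqref{energy}, we bound $\int\|f\|_\cH^2$, then $\sup\mathcal J$, and then $\sup\|\nabla f\|_2^2$. This proves (i) and (iii).

\step3{Proof of {\rm(ii)}}
We work on $I_{1/2}\times B_{1/2}$, where $|c|\les\|h\|_{\cH(1/2)}+\|F+G\|_2$. We have $\|Q_\la^2h\|_1\les\la\|h\|_4$, and $\|Z_i\|_1\les\la$ for $i\geq1$. If $c_0=0$, the claim follows from (i) and Duhamel's formula in $L^1$.

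In general, let $K=\eta^{-1/4}$ and $\psi=\chi_{K\la}Z_0$. The number $(Z_0,\psi)\sim\log K$ does not depend on $\la$, and $\|\psi\|_2\les\sqrt{\log K}$. Testing \eqref{eqh} against $\psi$ gives $c_0=\mathcal A'+c^\sharp$, where
\begin{gather*}
\mathcal A=\frac{(h,\psi)}{(Z_0,\psi)}=O(K\la\|h\|_4),\\
|c^\sharp|\les\big((\log K)^{-1/2}+\eta K^{5/2}\big)\|h\|_{\cH(1/2)}+\|F+G\|_2 .
\end{gather*}
Both $\mathcal AZ_0$ and $\mathcal A\la'\pa_\la Z_0$ are $O(\eta^{1/2}\|h\|_4)$ in $L^1$. So $h-\mathcal AZ_0$ solves the heat equation with a source of size $\omega S(h;1/2)+|F+G|_{1/2}$ in $L^1_{t,x}$. We conclude as before.\qed

\subsection{The linearized flow}

\begin{lemma}\label{dense}
For $0<t_0<T(u_0)$, the differential of $u_0\mapsto u(t_0)$ has dense range in $\dot H^1$.
\end{lemma}

\begin{proof}
We use the backward uniqueness argument of \cite{BT}. The potential $V=3u^2$ belongs to $L^2_tL^4_x$. For a nonzero $L^2$ solution $\psi$ of the adjoint equation, written in reversed time, the quotient $q=\|\nabla\psi\|_2^2/\|\psi\|_2^2$ satisfies
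$$q'\le\|V\psi\|_2^2/\|\psi\|_2^2\les\|V\|_4^2\,q,\qquad(\log\|\psi\|_2)'\ge-q-C\|V\|_4\sqrt q .$$
So $\psi$ does not vanish at $t=0$. By duality, the linearized flow from $0$ to any time $t\le t_0$ maps $C_c^\infty$ onto a dense subspace of $L^2$. For $0<t<t_0$, the linearized flow from $t$ to $t_0$ is bounded from $L^2$ to $H^1$. As $t\to t_0$, it tends strongly to the identity on $H^1$. The lemma follows.
\end{proof}

\end{document}
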